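\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{clm}[lem]{Claim}
\newtheorem{cor}[lem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\gl}{gl.dim}

\title{The word problem for one-relator associative algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Groups and Lie algebras with a single defining relation have solvable word
problem, by theorems of Magnus and Shirshov. It is a long-standing question
whether the same is true of associative algebras.

We show that it is not. Every finitely presented associative algebra, over any
commutative ring, can be embedded in an algebra with two generators and one
defining relation. Hence there is one integer polynomial in two non-commuting
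variables which defines an algebra with unsolvable word problem over every
nonzero commutative ring. Over a field we show also that the isomorphism problem
for one-relator algebras is unsolvable, and that every positive integer is the
global dimension of such an algebra.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $k$ be a nonzero commutative ring and let $k\langle X\rangle$ be the free
associative $k$--algebra on a finite set $X$. A \emph{one-relator algebra} is a
quotient $R=k\langle X\rangle/(f)$, where $(f)$ is the two-sided ideal generated
by a single element $f$. The word problem for $R$ asks for an algorithm which
decides whether a given polynomial lies in $(f)$. Unless we say otherwise,
algebras have an identity element and modules are unital left modules. An
\emph{embedding} is an injective $k$--linear multiplicative map, and is not
required to preserve the identity.

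Magnus \cite{Mag} solved the word problem for one-relator groups in 1932, and
Shirshov \cite{Sh} solved it for one-relator Lie algebras over a field in 1962.
The corresponding question for associative algebras has, to our knowledge,
remained open; see \cite{BK} and the introduction to \cite{MU}. Our main theorem
shows that one relation can carry the content of any finite set of relations.

\begin{Thm}\label{thm1}
Let $A$ be a finitely presented $k$--algebra. Then $A$ can be embedded in a
one-relator algebra $R=k\langle x,y\rangle/(f)$ on two generators. The relator and
the embedding are given by explicit formulae in terms of a presentation of $A$.
The generators can be chosen so that $f$ has zero constant term and the image of
$A$ lies in the ideal generated by $x$ and $y$.
\end{Thm}

The last sentence means that the theorem is equally true for algebras without
identity. The same applies to the next result, which answers the question.

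\begin{Thm}\label{thm2}
There is a polynomial $f\in\Z\langle x,y\rangle$ such that, for every nonzero
commutative ring $k$, the algebra $k\langle x,y\rangle/(f)$ has unsolvable word
problem. More precisely, no algorithm decides which elements of
$\Z\langle x,y\rangle$ become zero in this algebra.
\end{Thm}

Over a field the number of generators is best possible, since the word problem
for $k[x]/(f)$ is solved by division. If we allow more generators, we can identify
the resulting one-relator algebra exactly, and this gives the following.

\begin{Thm}\label{thm3}
Let $k$ be a field. There are a finite set $X$ and a one-relator algebra $L$ on
the generators $X$ such that no algorithm decides, given
$f\in\Z\langle X\rangle$, whether $k\langle X\rangle/(f)$ is isomorphic to $L$.
Nor is there an algorithm which decides whether $k\langle X\rangle/(f)$ is a
domain, or one which decides whether it can be embedded in a division ring.
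\end{Thm}

The earlier results on one-relator algebras over a field are positive ones. If
$f$ is homogeneous then the word problem is a matter of linear algebra, and if the
leading monomial of $f$ does not overlap itself then it is solved by the Diamond
Lemma \cite{Be2}. Further cases were settled by Gerasimov \cite{Ge}.
Makar-Limanov \cite{ML} proved the Freiheitssatz in characteristic zero, and Dicks
\cite{D} studied analogues of Lyndon's results on the cohomology of one-relator
groups. The closest negative result known to us concerns a different class: Gray
\cite{Gr} constructed a one-relator inverse monoid with unsolvable word problem.
We share with Gray the idea of a relation which makes certain elements invertible
on one side only. His proof depends on a submonoid of a one-relator group with
unsolvable membership problem, and nothing of that kind is needed here.

Our method resembles the one used by Collins \cite{C} to study intersections
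of conjugates of Magnus subgroups. There a distinguished generator shifts
subscripts, and a single equality in the group is unfolded into a chain of
equalities, each linked to the next by a downshift. The chain is then examined one
term at a time from an end, each equality being used to simplify the next. In a
group the downshift is injective, and Collins repeatedly reaches a contradiction
because a nontrivial word cannot be a downshift of itself. In an algebra a relation
$xw=1$ makes the downshift $x$ surjective while allowing it a kernel. A chain which
starts in this kernel can again be followed one term at a time, and we find that
its equalities can be prescribed at will. None of the theorems proved in
\cite{C} is used. We use the
idempotent attached to a one-sided inverse, which goes back to Jacobson \cite{J}.

\section{Structure of the proofs and a simple case}\label{sec2}

All three theorems come from one construction. We describe it here and state its
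two properties, whose proofs are given in Section~\ref{sec5}. If an element $x$
acts on a module $V$, we write $\ker_V x=\{v\in V : xv=0\}$.

\medskip
\noindent\textbf{Preliminary observations.}
Suppose that $xw=1$ in some algebra, and put $e=1-wx$.
\begin{enumerate}
\item[(i)] We have $e^2=e$, $xe=0$ and $ew=0$.
\item[(ii)] For every module $V$ we have $\ker_Vx=eV$, and $e$ acts as the identity
on this set.
\item[(iii)] For every $n\ge1$ we have $1-w^nx^n=\sum_{i=0}^{n-1}w^iex^i$, because
the sum telescopes.
\end{enumerate}

\medskip
\noindent\textbf{The construction.}
Let $F=k\langle X\rangle$, let $x\in X$ and $n\ge2$, and let
$r_1,\dots,r_{n-1}$ and $u$ be arbitrary elements of $F$. Define
$g_n,\dots,g_1,g_0\in F$ by
\begin{equation}\label{eq:g}
g_n=u,\qquad g_i=xg_{i+1}-r_i\quad(1\le i\le n-1),\qquad g_0=1 .
\end{equation}
Since $g_0=1$, the equations
\begin{equation}\label{eq:b}
\sum_{j=0}^{i}b_jg_{i-j}=g_{i+1}\qquad(0\le i\le n-1)
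\end{equation}
determine elements $b_0,\dots,b_{n-1}$ of $F$ in turn. Put
\begin{equation}\label{eq:h}
h=b_0+b_1x+\dots+b_{n-1}x^{n-1}.
\end{equation}
Thus $h$ is a polynomial with integer coefficients in $x$, $u$ and the $r_i$.
Finally choose any $c\in F$, which may depend on $h$, and put
\begin{equation}\label{eq:f}
w=h+cx^n,\qquad f=xw-1 .
\end{equation}

The first property is that the one relation $f=0$ forces all the $r_i$ to vanish
on the kernel of $x$.

\begin{prop}\label{prop:forward}
Let $V$ be an $F$--module with $fV=0$ and let $v\in\ker_Vx$. Then $r_iv=0$ for
$1\le i\le n-1$, and $uv=w^nv$.
\end{prop}

The second is a converse, which supplies modules annihilated by $f$.

\begin{prop}\label{prop:back}
Let $V$ be an $F$--module and let $\tau$ be a $k$--linear endomorphism of $V$ with
$x\tau=1$. Suppose that for every $v\in\ker_Vx$ we have $r_iv=0$ for
$1\le i\le n-1$, and $uv=\tau^nv$. Suppose also that $c$ acts on $V$ as
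$(\tau-h)\tau^n$. Then $w$ acts on $V$ as $\tau$, and so $fV=0$.
\end{prop}

\noindent\textbf{The case $n=2$.}
The reason for Proposition~\ref{prop:forward} is already visible when there is a
single element $r=r_1$. Writing $g=g_1=xu-r$, the relation is
\[
x\bigl(g+(u-g^2)x+cx^2\bigr)=1 .
\]
Let $xv=0$. Applied to $v$, the relation gives $x(gv)=v$. We now know the effect
of every power of $x$ on $gv$, and so we can apply the relation to $gv$ and
simplify. The result is $x\bigl(g^2v+(u-g^2)v\bigr)=gv$. This says that $xuv=gv$,
that is, $rv=0$.

\medskip
In the applications, $A$ is given by a presentation
\begin{equation}\label{eq:A}
A=k\langle a_1,\dots,a_m\rangle/(p_1,\dots,p_l),\qquad m\ge1 .
\end{equation}
We choose elements $s_1,\dots,s_m$ of $F$, and for a polynomial $q$ in the $a_j$
we write $q(s)$ for $q(s_1,\dots,s_m)$. We take $n=m+l+1$ and
\begin{equation}\label{eq:r}
(r_1,\dots,r_{n-1})=\bigl(xs_1,\dots,xs_m,\ p_1(s),\dots,p_l(s)\bigr).
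\end{equation}
These elements annihilate $\ker_Vx$ precisely when $\ker_Vx$ is invariant under
the $s_j$ and becomes an $A$--module on letting $a_j$ act as $s_j$. In
Section~\ref{sec3} the elements $s_j$, $u$ and $c$ are polynomials in two
generators. In Section~\ref{sec4} they are independent generators.

\section{The case of two generators: Theorems \ref{thm1} and \ref{thm2}}\label{sec3}

Let $A$ be as in \eqref{eq:A} and let $F=k\langle x,y\rangle$. Put
\[
t=x^my,\qquad s_j=(1-tx)x^{j-1}y\quad(1\le j\le m),\qquad u=t^n .
\]
Define the $r_i$ by \eqref{eq:r} and $h$ by \eqref{eq:g}--\eqref{eq:h}. Take
$c=(t-h)t^n$ and define $w$ and $f$ by \eqref{eq:f}. Let $R=F/(f)$ and $e=1-wx$.
We use the same symbols for elements of $F$ and for their images in $R$.

\begin{clm}\label{clm:hom}
The rule $\theta\bigl(q(a_1,\dots,a_m)\bigr)=q(s)e$ defines a $k$--linear
multiplicative map $\theta\colon A\to eRe$, and $\theta(1)=e$.
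\end{clm}

\begin{proof}
Apply Proposition~\ref{prop:forward} to the module $R$. By observation (ii) we
have $\ker_Rx=eR$. Hence $eR$ is an $A$--module on which $a_j$ acts as left
multiplication by $s_j$. The element $q(s)e$ is the result of letting
$q(a_1,\dots,a_m)\in A$ act on $e\in eR$. So $\theta$ is well defined and
$k$--linear, and its values lie in $eRe$. Since $e$ acts as the identity on $eR$,
we have
\[
q(s)e\cdot q'(s)e=q(s)q'(s)e
\]
for all polynomials $q$ and $q'$. Thus $\theta$ is multiplicative.
\end{proof}

\begin{clm}\label{clm:inj}
The map $\theta$ is injective.
\end{clm}

\begin{proof}
Let $V$ consist of the sequences $(\alpha_0,\alpha_1,\dots)$ of elements of $A$
with finitely many nonzero terms. Make $V$ an $F$--module by setting
\begin{align*}
x(\alpha_0,\alpha_1,\alpha_2,\dots)&=(\alpha_1,\alpha_2,\dots),\\
y(\alpha_0,\alpha_1,\alpha_2,\dots)&=(a_1\alpha_0,\dots,a_m\alpha_0,\,0,\,
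\alpha_0,\alpha_1,\dots).
\end{align*}
Then $t=x^my$ acts as the upshift
$\tau\colon(\alpha_0,\alpha_1,\dots)\mapsto(0,\alpha_0,\alpha_1,\dots)$, and
$x\tau=1$. The element $1-tx$ acts as the projection onto
$\ker_Vx=\{(\alpha,0,0,\dots):\alpha\in A\}$, and therefore
\[
s_j(\alpha_0,\alpha_1,\dots)=(a_j\alpha_0,0,0,\dots).
\]
It follows that all the elements \eqref{eq:r} annihilate $\ker_Vx$. Moreover $u$
acts as $\tau^n$ and $c$ acts as $(\tau-h)\tau^n$. By
Proposition~\ref{prop:back}, $V$ is an $R$--module. For $\alpha\in A$ the element
$\theta(\alpha)$ sends $(1,0,0,\dots)$ to $(\alpha,0,0,\dots)$. Hence
$\theta(\alpha)=0$ implies $\alpha=0$.
\end{proof}

\begin{clm}\label{clm:aug}
There is a homomorphism $\varepsilon\colon R\to k$ with
$\varepsilon(x)=\varepsilon(y)=1$, and it vanishes on $\theta(A)$.
\end{clm}

\begin{proof}
Let $x$ and $y$ act as the identity on $V=k$. Then $t$ acts as $\tau=1$ and
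$\ker_Vx=0$, so the hypotheses of Proposition~\ref{prop:back} hold. Thus $f$ acts
as $0$ and $w$ acts as $1$. This gives $\varepsilon$, and $\varepsilon(e)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By Claims~\ref{clm:hom} and~\ref{clm:inj}, $\theta$ is an embedding of $A$ in $R$.
Now rewrite everything in terms of the free generators $x-1$ and $y-1$ of $F$. By
Claim~\ref{clm:aug}, $f$ then has zero constant term, and $\theta(A)$ lies in
$\ker\varepsilon$, which is the ideal generated by the new generators.
\end{proof}

Note that $\ker\varepsilon$ is the algebra without identity presented by the new
generators and the single relator $f$.

\begin{proof}[Proof of Theorem~\ref{thm2}]
By the theorem of Markov \cite{Mar} and Post \cite{P} there is a finitely
presented monoid
\[
M=\langle a_1,\dots,a_m\mid U_1=W_1,\dots,U_l=W_l\rangle
\]
with unsolvable word problem. The monoid algebra $A=kM$ has the presentation
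\eqref{eq:A} with $p_i=U_i-W_i$. The polynomials $s_j$, $e$ and $f$ constructed
above then have integer coefficients and do not depend on $k$. Let $U$ and $W$ be
words in the $a_j$. Since $k\ne0$, they are equal in $M$ if and only if they are
equal in $A$. By Claims~\ref{clm:hom} and~\ref{clm:inj}, this happens if and only
if the integer polynomial
\[
\bigl(U(s)-W(s)\bigr)e
\]
is zero in $k\langle x,y\rangle/(f)$. This polynomial can be computed from $U$ and
$W$, so a solution of the word problem for $k\langle x,y\rangle/(f)$ would give one
for $M$.
\end{proof}

\section{The case of independent generators: Theorem \ref{thm3}}\label{sec4}

Again let $A$ be as in \eqref{eq:A}, but now let
$F=k\langle x,y,z,s_1,\dots,s_m\rangle$. Define the $r_i$ by \eqref{eq:r}, take
$u=y$ and $c=z$, and define $h$, $w$ and $f$ by \eqref{eq:g}--\eqref{eq:f}. Observe
that $h$ does not involve $z$. We write $R(A)=F/(f)$.

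To describe this algebra, let $T(A)$ be the algebra with generators
$x,t,\sigma_1,\dots,\sigma_m$ and relations
\begin{equation}\label{eq:T}
xt=1,\qquad \sigma_j=e\sigma_je\quad(1\le j\le m),\qquad
p_i(\sigma)e=0\quad(1\le i\le l),
\end{equation}
where $e$ stands for $1-tx$. Let $Q(A)$ be obtained from $T(A)$ by adjoining
further generators $y',s_1',\dots,s_m'$ and no further relations.

\begin{prop}\label{prop:iso}
The one-relator algebra $R(A)$ is isomorphic to $Q(A)$.
\end{prop}

\begin{proof}
Write $R=R(A)$ and $Q=Q(A)$. Define $\phi\colon F\to Q$ by
\[
\phi(x)=x,\qquad \phi(y)=t^ne+y'x,\qquad \phi(s_j)=\sigma_j+s_j'x,\qquad
\phi(z)=\bigl(t-\phi(h)\bigr)t^n .
\]
The last formula makes sense because $h$ does not involve $z$. Regard $Q$ as an
$F$--module through $\phi$, and let $\tau$ be left multiplication by $t$. If $v$
lies in $\ker_Qx=eQ$, then $\phi(y)v=t^nv$ and $\phi(s_j)v=\sigma_jv\in eQ$. Hence
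$\phi(xs_j)v=0$ and $\phi(p_i(s))v=p_i(\sigma)ev=0$. Proposition~\ref{prop:back}
therefore applies, and gives $\phi(w)=t$ and $\phi(f)=0$. So $\phi$ induces a
homomorphism $R\to Q$, which we also call $\phi$.

In the other direction, put $\bar e=1-wx\in R$. Applying
Proposition~\ref{prop:forward} to the elements of $\ker_Rx=\bar eR$, we obtain
\begin{equation}\label{eq:inR}
s_j\bar eR\subseteq\bar eR,\qquad p_i(s)\bar e=0,\qquad y\bar e=w^n\bar e .
\end{equation}
The first of these gives $s_j\bar e=\bar e(s_j\bar e)\bar e$, and together with
the second it gives $p_i(s_1\bar e,\dots,s_m\bar e)\bar e=p_i(s)\bar e=0$. Thus the
relations \eqref{eq:T} are respected by the assignment
\[
\psi(x)=x,\quad \psi(t)=w,\quad \psi(\sigma_j)=s_j\bar e,\quad
\psi(y')=yw,\quad \psi(s_j')=s_jw,
\]
which therefore defines a homomorphism $\psi\colon Q\to R$.

Both composites fix $x$. Using \eqref{eq:inR} we find that
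\[
\psi\phi(y)=w^n\bar e+ywx=y\bar e+y(1-\bar e)=y,\qquad
\psi\phi(s_j)=s_j\bar e+s_jwx=s_j .
\]
It follows that $\psi\phi(h)=h$, and so $\psi\phi(z)=(w-h)w^n=zx^nw^n=z$.
Conversely $\phi\psi(t)=\phi(w)=t$. Since $xe=0$ and $et=0$, we also have
\begin{align*}
\phi\psi(\sigma_j)&=(\sigma_j+s_j'x)e=\sigma_j,\\
\phi\psi(y')&=(t^ne+y'x)t=y',\\
\phi\psi(s_j')&=(\sigma_j+s_j'x)t=s_j' .
\end{align*}
Hence $\phi$ and $\psi$ are mutually inverse.
\end{proof}

For the rest of this section $k$ is a field. Let $L_m$ be the algebra obtained from
$k[x,x^{-1}]$ by adjoining $m+1$ free non-commuting generators. It is a subalgebra
of the group algebra of a free group, and so it can be embedded in a division ring
by the Mal'cev--Neumann theorem \cite{N}.

\begin{clm}\label{clm:dich}
If $A=0$ then $R(A)\cong L_m$. If $A\ne0$ then $R(A)$ is not a domain.
\end{clm}

\begin{proof}
By Proposition~\ref{prop:iso} we may work with $Q(A)$. The relations \eqref{eq:T}
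make $eT(A)$ an $A$--module, with $a_j$ acting as $\sigma_j$. If $A=0$ it follows
that $e=0$. The relations are then equivalent to $xt=tx=1$ and
$\sigma_1=\dots=\sigma_m=0$, so that $Q(A)\cong L_m$.

Suppose that $A\ne0$, and let $V$ be the space of sequences used in
Claim~\ref{clm:inj}. Let $x$ and $t$ act as the downshift and the upshift, let
$\sigma_j$ send $(\alpha_0,\alpha_1,\dots)$ to $(a_j\alpha_0,0,0,\dots)$, and let
$y'$ and the $s_j'$ act as zero. This makes $V$ a $Q(A)$--module on which neither
$x$ nor $e$ acts as zero. Since $xe=0$, the algebra $Q(A)$ is not a domain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
We use a standard device to turn a word problem into a triviality problem. Let $M$
be a finitely presented monoid with unsolvable word problem. For words $U,W$ in
its generators, let $A_{U,W}$ be obtained from $kM$ by adjoining two generators
$\beta,\gamma$ and the relation $\beta(U-W)\gamma=1$.

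If $U=W$ in $M$ then $A_{U,W}=0$. Otherwise $d=U-W$ is a nonzero element of $kM$.
Let $E$ be the direct sum of a countably infinite number of copies of $kM$. Both
$E$ and $dE$ have countably infinite dimension over $k$. We can therefore let
$\gamma$ act as a linear isomorphism from $E$ onto a complement of $\ker_Ed$. Then
$d\gamma$ is injective, and we let $\beta$ act as a linear left inverse of it. This
makes $E$ a module over $A_{U,W}$, and so $A_{U,W}\ne0$.

All the algebras $A_{U,W}$ are presented on the same number $m$ of generators, by
relators with integer coefficients. So the algebras $R(A_{U,W})$ have a common
generating set $X$, and their relators are elements of $\Z\langle X\rangle$ which
can be computed from $U$ and $W$. Put $L=R(A_{U,U})$ for some fixed word $U$, so
that $L\cong L_m$. If $U=W$ in $M$ then, by Claim~\ref{clm:dich}, $R(A_{U,W})$ is
isomorphic to $L$, can be embedded in a division ring, and is a domain. If
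$U\ne W$ in $M$ then it has none of these three properties. An algorithm
recognising any one of them would solve the word problem for $M$.
\end{proof}

\section{Technical results}\label{sec5}

It remains to prove Propositions~\ref{prop:forward} and~\ref{prop:back}. We return
to the general setting of \eqref{eq:g}--\eqref{eq:f}, and use nothing from
Sections~\ref{sec3} and~\ref{sec4}.

Let $V$ be any $F$--module and let $v\in\ker_Vx$. Put $v_i=g_iv$ for
$0\le i\le n$, so that $v_0=v$ and $v_n=uv$. We consider the chain of equalities
\[
xv_1=v_0,\qquad xv_2=v_1,\qquad\dots,\qquad xv_n=v_{n-1},
\]
which say that $x$ lowers subscripts by one. We refer to $xv_i=v_{i-1}$ as
$(E_i)$. Whether or not these equalities hold, \eqref{eq:g} gives
\begin{equation}\label{eq:defect}
xv_{i+1}-v_i=r_iv\qquad(1\le i\le n-1).
\end{equation}

\begin{lem}\label{lem:step}
Let $0\le i\le n-1$ and suppose that $(E_1),\dots,(E_i)$ hold, there being no
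assumption when $i=0$. Then $wv_i=hv_i=v_{i+1}$.
\end{lem}

\begin{proof}
The hypothesis gives $x^jv_i=v_{i-j}$ for $0\le j\le i$. Since $xv_0=0$, it also
gives $x^jv_i=0$ for $j>i$. In particular $x^nv_i=0$, and so $wv_i=hv_i$. By
\eqref{eq:h} and \eqref{eq:b},
\[
hv_i=\sum_{j=0}^{i}b_jv_{i-j}=\Bigl(\sum_{j=0}^{i}b_jg_{i-j}\Bigr)v
=g_{i+1}v=v_{i+1}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:forward}]
Let $0\le i\le n-1$ and suppose that $(E_1),\dots,(E_i)$ hold. Since $xw$ acts as
the identity on $V$, Lemma~\ref{lem:step} gives
\[
v_i=xwv_i=xv_{i+1},
\]
which is $(E_{i+1})$. By induction all of $(E_1),\dots,(E_n)$ hold. Now
\eqref{eq:defect} shows that $r_iv=0$ for $1\le i\le n-1$. Moreover
Lemma~\ref{lem:step} gives $wv_i=v_{i+1}$ for $0\le i\le n-1$, and hence
$w^nv=v_n=uv$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:back}]
Let $v\in\ker_Vx$. By hypothesis $v_n=\tau^nv$, and \eqref{eq:defect} gives
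$v_i=xv_{i+1}$ for $1\le i\le n-1$. Since $x\tau=1$, it follows that
$v_i=\tau^iv$ for $1\le i\le n$, and this is also true for $i=0$. Thus all the
equalities $(E_i)$ hold, and Lemma~\ref{lem:step} gives
\[
(\tau-h)\tau^iv=0\qquad(0\le i\le n-1).
\]
This is true for every $v$ in $\ker_Vx=(1-\tau x)V$. Using observation (iii) in the
algebra of $k$--linear endomorphisms of $V$, we deduce that
\[
(\tau-h)(1-\tau^nx^n)=\sum_{i=0}^{n-1}(\tau-h)\tau^i(1-\tau x)x^i=0 .
\]
Therefore, as operators on $V$, we have
$\tau=h+(\tau-h)\tau^nx^n=h+cx^n=w$.
\end{proof}

This completes the proofs of Theorems~\ref{thm1}--\ref{thm3}.

\section{Final remarks}\label{sec6}

A one-relator group has cohomological dimension at most two or infinite, by a
theorem of Lyndon \cite{Ly}. Proposition~\ref{prop:iso} shows that one-relator
algebras are subject to no such restriction.

\begin{cor}\label{cor:gl}
Let $k$ be a field and let $A$ be a nonzero finitely presented $k$--algebra. Then
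the left global dimensions satisfy $\gl R(A)=\max\{1,\gl A\}$. In particular every
positive integer is the global dimension of a one-relator algebra.
\end{cor}

\begin{proof}
We use the following theorem of Bergman \cite[Corollary 2.5]{Be1}. If two rings
contain a common semisimple Artinian subring, and the larger of their global
dimensions is positive, then it is the global dimension of their coproduct over
that subring.

The algebra $J=k\langle x,t\rangle/(xt-1)$ is the Leavitt path algebra of a finite
graph, and so it is hereditary \cite{AMP}. It is not semisimple, since
$xt=1\ne tx$. Thus $\gl J=1$. The presentation \eqref{eq:T} exhibits $T(A)$ as the
coproduct of $J$ and $A\times k$ over $k\times k$, where $(1,0)$ is identified
with $e\in J$. Hence $\gl T(A)=\max\{1,\gl A\}$. Finally $R(A)\cong Q(A)$ is the
coproduct over $k$ of $T(A)$ and a free algebra, and the latter has global
dimension one. For the last assertion, take $A$ to be a commutative polynomial
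ring.
\end{proof}

Belyaev \cite{Bel} proved that, over a field which is finitely generated over its
prime subfield, every finitely generated recursively presented algebra can be
embedded in a finitely presented one. Conversely, the relations of a finitely
generated subalgebra of a finitely presented algebra can be enumerated. So
Theorem~\ref{thm1} has the following consequence.

\begin{cor}
Let $k$ be a field which is finitely generated over its prime subfield. A finitely
generated $k$--algebra can be embedded in a two-generator one-relator algebra if
and only if it is recursively presented.
\end{cor}

If $A$ has a homomorphism $\eta$ onto $k$, then the embedding of
Theorem~\ref{thm1} can be made to preserve the identity, by sending $\alpha$ to
$\theta(\alpha)+\eta(\alpha)(1-e)$. Taking $A$ to be a group algebra, we see that
every finitely presented group is a subgroup of the group of units of a
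two-generator one-relator algebra.

Our results do not decide the word problem for monoids with one defining relation,
for which see \cite{NB}. The algebra of such a monoid has a relator which is a
difference of two monomials, whereas the relators constructed here depend on the
additive cancellation built into \eqref{eq:b}. Indeed Adian \cite{A} showed that a
monoid defined by a single relation of the form $W=1$ has solvable word problem, so
the construction has no direct counterpart for monoids.

\end{document}
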